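\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem*{known}{Theorem}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defin}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title{Recurrence at criticality and diffusion in the transient phase\\ for the VRJP and the ERRW}
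\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On $\Z^d$, $d\geq 3$, the vertex-reinforced jump process (VRJP) and the edge-reinforced random walk (ERRW) each have a unique critical initial weight, by a monotonicity theorem of Poudevigne-Auboiron. We prove that both processes are recurrent at their critical weight. We also determine their diffusive scaling limit in the whole transient phase. The VRJP converges to a non-degenerate Brownian motion for every supercritical weight. The supercritical ERRW does so if and only if its initial weight exceeds $1/(4d-2)$. Finally, on any weighted graph on which the VRJP is transient, we prove that the martingale of Sabot and Zeng is bounded in every $L^p$. The first and last results confirm two predictions of Berger, Legrand, Poudevigne-Auboiron and Sabot.
\end{abstract}

\section{Introduction and results}

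\subsection{Introduction}

The edge-reinforced random walk (ERRW) of Coppersmith and Diaconis \cite{CD} and the vertex-reinforced jump process (VRJP), first studied by Davis and Volkov \cite{DV}, are walks that are attracted by their own past. Sabot and Tarr\`es \cite{ST} showed that the ERRW is a VRJP with random weights, and that the VRJP moves in a random environment given by the supersymmetric hyperbolic sigma model of \cite{DSZ}. On $\Z^d$ with $d\geq 3$, both walks are recurrent for small initial weights (\cite{ST}, based on \cite{DS}, and \cite{ACK}). For large initial weights they are transient (\cite{ST}, based on \cite{DSZ}, and \cite{DST}) and satisfy a functional central limit theorem \cite{SZ}. Poudevigne-Auboiron \cite{P} then found a monotonicity in the weights, which shows that a single critical weight separates recurrence from transience.

This left open what happens at the critical weight, and whether a transient walk must be diffusive. Both questions can be phrased in terms of a positive martingale introduced by Sabot and Zeng \cite{SZ}. Its limit vanishes exactly when the walk is recurrent, and bounds on its moments give diffusivity. On trees, the critical VRJP is recurrent \cite{BS,Rap} and the martingale has all its moments bounded in the transient phase \cite{Rap}. On $\Z^d$, Rapenne \cite{Rap} proved uniform integrability in the transient phase. Berger, Legrand, Poudevigne-Auboiron and Sabot \cite{BLPS} obtained a moment of order slightly larger than $1$ on the half-space, and all moments for $d\geq 4$ above the critical weight of slabs. They conjectured that all moments are bounded in the whole transient phase. In dimension $3$ this was not known for any weight. They also predicted that the critical VRJP is recurrent, in contrast with directed polymers, whose martingale survives at criticality \cite{JL}.

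In this paper we prove both statements, as well as the recurrence of the critical ERRW, and we deduce the scaling limits of the two walks. The main idea is that the reinforcement itself helps the walk to escape. A VRJP that has spent a long time at its starting point continues as a VRJP whose weights are very large near that point, and nowhere smaller than they were. By monotonicity, if the original walk is transient, the new one is very unlikely to double its local time before leaving for good. Iterating this gives all moments. These moments then bound a derivative with respect to the weights, uniformly in the volume, and it follows that transience is an open condition.

\subsection{Statement of the results}

Let $(V,E)$ be a connected, locally finite graph with positive weights $(W_e)_{e\in E}$. The VRJP $(Y_s)_{s\geq0}$ jumps from its current position $x$ to a neighbour $y$ at rate
\[
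W_{xy}L_y(s),\qquad\text{where}\quad L_y(s):=1+\int_0^s 1_{Y_r=y}\,\dd r .
\]
Its \emph{jump chain} is the sequence of its successive positions. The ERRW with initial weight $a$ is a discrete-time walk. It leaves its position along an edge chosen with probability proportional to $a$ plus the number of earlier crossings of that edge. A walk is recurrent if it visits every vertex infinitely often, and transient if it visits every vertex finitely often.

\begin{known}[Theorem 1 of \cite{ST}]
If the weights $W_e$ are independent $\mathrm{Gamma}(a,1)$ variables, the averaged law of the jump chain of the VRJP is the law of the ERRW with initial weight $a$.
\end{known}

\begin{known}[Theorems 2 and 3 of \cite{P}]
Let $d\geq3$. There are $w_d,a_d\in(0,\infty)$ with the following properties. On $\Z^d$, the VRJP with constant weight $w$ is a.s.\ recurrent for $w<w_d$ and a.s.\ transient for $w>w_d$. The ERRW with initial weight $a$ is a.s.\ recurrent for $a<a_d$ and a.s.\ transient for $a>a_d$.
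\end{known}

Our first result settles the remaining case.

\begin{theo}\label{th:crit}
Let $d\geq 3$. The VRJP on $\Z^d$ with weight $w_d$ and the ERRW on $\Z^d$ with initial weight $a_d$ are almost surely recurrent.
\end{theo}

The next two results therefore cover the whole transient phase. In both, $\mathbf B$ is a standard Brownian motion in $\R^d$, and the convergence is in law for the Skorokhod topology on compact time intervals.

\begin{theo}\label{th:vrjp}
Let $d\geq3$ and $w>w_d$, and let $X$ be the jump chain of the VRJP on $\Z^d$ with weight $w$. There exists $\sigma\in(0,\infty)$ such that $(X_{\lfloor nt\rfloor}/\sqrt n)_{t\geq0}$ converges to $\sigma\mathbf B$.
\end{theo}

\begin{theo}\label{th:errw}
Let $d\geq3$ and $a>a_d$, and let $X$ be the ERRW on $\Z^d$ with initial weight $a$. There exists $\sigma\in[0,\infty)$ such that $(X_{\lfloor nt\rfloor}/\sqrt n)_{t\geq0}$ converges to $\sigma\mathbf B$. Moreover,
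\[
\sigma>0\quad\Longleftrightarrow\quad a>\frac1{4d-2}.
\]
\end{theo}

The threshold comes from traps made of one edge. An ERRW that reaches a fresh edge crosses it $n$ times in a row with probability of order $n^{-(2d-1)a-1/2}$, and this is summable exactly when $a>1/(4d-2)$. On the regular tree of degree $2d$, the critical weight is smaller than $1/(4d-2)$ when $d$ is large, by the criterion of \cite{Pem}. This suggests that the ERRW has a transient subdiffusive phase in high dimension, but we do not prove that $a_d<1/(4d-2)$ for any $d$. Nor do we address exponential localization below the critical weight, which is also predicted in \cite{BLPS}.

Our other results concern the environment. The $\beta$-field of \cite{STZ,SZ} is the positive random field $(\beta_x)_{x\in V}$ such that, for every finitely supported $\lambda\geq0$,
\begin{equation}\label{eq:laplace}
\E\Big(e^{-\sum_x\lambda_x\beta_x}\Big)=\prod_{\{x,y\}\in E}e^{-W_{xy}\left(\sqrt{(1+\lambda_x)(1+\lambda_y)}-1\right)}\prod_{x\in V}\frac1{\sqrt{1+\lambda_x}} .
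\end{equation}
The matrix $H:=2\beta-W$ is positive definite on finite sets. For a finite set $\Lambda\subsetneq V$, let $\psi_\Lambda$ be the solution of $H\psi_\Lambda=0$ on $\Lambda$ with $\psi_\Lambda=1$ outside $\Lambda$.

\begin{known}[Theorem 1 and Propositions 3 and 5 of \cite{SZ}]
Let $V$ be infinite and let $(\Lambda_n)$ be finite connected sets increasing to $V$. Then $\psi_{\Lambda_n}(x)$ is a positive martingale for the filtration $\sigma(\beta_{\Lambda_n})$, and its limit $\psi(x)$ does not depend on $(\Lambda_n)$. Almost surely, $\psi$ is positive everywhere or zero everywhere. The probability that it is positive equals the probability that the VRJP is transient. On $\Z^d$ with constant or i.i.d.\ Gamma weights, this probability is $0$ or $1$.
\end{known}

\begin{theo}\label{th:moments}
Consider any infinite, connected, locally finite graph with positive weights. If the VRJP is transient with positive probability, then for every vertex $x$ and every $p\geq1$,
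\[
\sup_n\ \E\left(\psi_{\Lambda_n}(x)^p+\psi_{\Lambda_n}(x)^{-p}\right)<\infty .
\]
\end{theo}

Applied to $\Z^d$, this proves the moment conjecture of \cite{BLPS}.

We end with the technical statement behind Theorems \ref{th:crit}, \ref{th:vrjp} and \ref{th:errw}. To treat the two walks together, we consider two families of weights on $\Z^d$, indexed by the same letter $a>0$:
\[
\text{(V)}\ \ W_e=a\text{ for all }e,\qquad\qquad \text{(E)}\ \ \text{the }W_e\text{ are i.i.d.\ }\mathrm{Gamma}(a,1).
\]
We write $\E_a$ for the expectation over $W$ and $\beta$. Distances on $\Z^d$ are taken in the sup norm $|\cdot|$. A box is a product of finite intervals, and $B_m(x):=\{y:|y-x|\leq m\}$. An edge \emph{meets} a set if at least one of its endpoints lies in it.

\begin{defin}
For a box $\Lambda$ and an integer $m\geq1$, let
\[
Z_{\Lambda,m}(x):=\frac1{(2m+1)^d}\sum_{y\in B_m(x)}\psi_\Lambda(y),\qquad
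\kappa_{\Lambda,m}(a):=\max_{x\in\Z^d}\E_a\Big(\big(\sqrt{Z_{\Lambda,m}(x)}-1\big)^2\Big).
\]
Given also $b>0$, a vertex $x$ is \emph{good} if every edge meeting $B_m(x)$ has weight at least $b$, and \emph{bad} otherwise.
\end{defin}

In case (V) all vertices are good as soon as $b\leq a$. Bad vertices only matter for the ERRW.

\begin{theo}\label{th:main}
Let $d\geq3$. There are numbers $\eps_p>0$, $p\geq1$, and $\eps_*=\eps_*(d)\in(0,1)$ such that the following holds in both cases \textup{(V)} and \textup{(E)}. Let $I\subset(0,\infty)$ be a compact interval, let $a\in I$, $m\geq1$ and $b>0$, and let $\Lambda$ be a box.
\begin{enumerate}
\item[(i)] If $\kappa_{\Lambda,m}(a)\leq\eps_p$, then for all $x$,
\[
\E_a\left(\left(\psi_\Lambda(x)^p+\psi_\Lambda(x)^{-p}\right)1_{x\text{ good}}\right)\leq C(d,I,m,b,p).
\]
\item[(ii)] If $\kappa_{\Lambda,m}(a)\leq\eps_*$, then for all $x$,
\[
\Big|\frac{\dd}{\dd a}\E_a\sqrt{Z_{\Lambda,m}(x)}\Big|\leq C(d,I,m).
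\]
\end{enumerate}
\end{theo}

It is essential that the thresholds do not depend on $m$ and that the constants do not depend on $\Lambda$. Below, the value of $C$ may change from line to line.

\section{The field on a finite graph}

In this section and the next, the graph is finite and connected. Parallel edges are allowed, and $W_{ij}$ is the total weight between $i$ and $j$.

\subsection{Known facts}

For a vertex $o$, called the root, let $\bP_o=\bP_o^W$ be the law of $\psi=e^u$, where $u_o=0$ and $(u_x)_{x\neq o}$ has density
\begin{equation}\label{eq:density}
(2\pi)^{-\frac{|V|-1}2}\,e^{-\sum_xu_x}\,e^{-\sum_{\{x,y\}}W_{xy}(\cosh(u_x-u_y)-1)}\Big(\sum_{T}\prod_{\{x,y\}\in T}W_{xy}e^{u_x+u_y}\Big)^{1/2}.
\end{equation}
The last sum is over spanning trees. With $\psi$ we associate the conductances $c_{xy}:=W_{xy}\psi(x)\psi(y)$. We use four facts.

\medskip\noindent\textbf{Mixture} (Theorem 2 of \cite{ST}). After the time change $s\mapsto\sum_y(L_y(s)^2-1)$, the VRJP started at $o$ is a mixture, under $\bP_o$, of Markov jump processes with rates $\frac12W_{xy}\psi(y)/\psi(x)$ from $x$ to $y$. In the new time scale, the time spent at $y$ is $L_y^2-1$. Given $\psi$, the jump chain is the random walk with conductances $c$.

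\medskip\noindent\textbf{Change of root.} If $\Phi\geq0$ is homogeneous of degree one, then $\bE_o(\Phi(\psi))$ does not depend on $o$. Indeed, the product of \eqref{eq:density} and $\Phi(e^u)$ is unchanged when a constant is added to $u$. In particular $\bE_o(\psi(x))=1$.

\medskip\noindent\textbf{Elimination} (Theorem 3 of \cite{STZ} and Lemma 5 of \cite{SZ}). The field $\psi=\psi_{V\setminus\{o\}}$ has law $\bP_o$. Let $U\subset V\setminus\{o\}$. The law of $\beta_U$ depends only on the weights of the edges meeting $U$. The matrix $H_{UU}^{-1}$ has non-negative entries, and $\psi|_U=H_{UU}^{-1}W_{UU^c}\,\psi|_{U^c}$. Given $\beta_U$, the restriction $\psi|_{U^c}$ has law $\bP_o^{W+\check W}$ on the vertex set $U^c$, where
\[
\check W:=W_{U^cU}H_{UU}^{-1}W_{UU^c}
\]
and diagonal entries are ignored. On an infinite graph, $\psi_\Lambda$ has law $\bP_\delta$ on the \emph{wired graph}, in which $V\setminus\Lambda$ is merged into one vertex $\delta$.

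\medskip\noindent\textbf{Monotonicity} (Theorem 6 of \cite{P}). If $f$ is convex and $\mu\geq0$ is deterministic, then $\bE_o^W\big(f(\sum_x\mu(x)\psi(x))\big)$ is non-increasing in each weight. Zero weights are allowed, provided the graph stays connected.

\subsection{Two vertices}

Let $i\neq j$, and consider the network with conductances $c$. Let $\varphi_{ij}$ be the function equal to $0$ at $i$, equal to $1$ at $j$ and harmonic elsewhere. Let $\cC(i,j)$ be the effective conductance, and define the \emph{effective weight}
\[
\omega_{ij}:=\frac{\cC(i,j)}{\psi(i)\psi(j)}\geq W_{ij}.
\]
Both $\varphi_{ij}$ and $\omega_{ij}$ are unchanged when $\psi$ is multiplied by a constant. For $w>0$, set
\[
\pi_w(t):=\sqrt{\frac w{2\pi}}\,e^{-w(\cosh t-1)} .
\]
The next lemma is the reduction to two points of \cite{P}, in the form we need.

\begin{lem}\label{lem:two}
There are a random number $\omega\geq W_{ij}$ and random functions $h_i,h_j\geq0$ on $V$, with $h_i(i)=h_j(j)=1$ and $h_i(j)=h_j(i)=0$, such that the following holds. The law of $(h_i,h_j,\omega-W_{ij})$ does not depend on $W_{ij}$. With $\psi^t:=e^{-t/2}h_i+e^{t/2}h_j$, for every root $o$ and every $\Phi\geq0$ homogeneous of degree one,
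\begin{equation}\label{eq:two}
\bE_o(\Phi(\psi))=\E\int_\R\pi_\omega(t)\,\Phi(\psi^t)\,\dd t .
\end{equation}
For the field $\psi^t$ we have $\omega_{ij}=\omega$ and $\varphi_{ij}=e^{t/2}h_j/\psi^t$.
\end{lem}

\begin{proof}
We may take $o=i$. Eliminate $U=V\setminus\{i,j\}$. Extend $h_i$ and $h_j$ to $U$ by requiring $Hh_i=Hh_j=0$ there, and put $\omega:=W_{ij}+\check W_{ij}=\sum_yW_{iy}h_j(y)$. Given $\beta_U$, the variable $t=u_j$ has density $e^{-t/2}\pi_\omega(t)$, by \eqref{eq:density} for two vertices. Since $\psi=e^{t/2}\psi^t$, this gives \eqref{eq:two}.

As $Hh_j=H\psi^t=0$ on $U$, the ratio $e^{t/2}h_j/\psi^t$ is harmonic on $U$ for the conductances associated with $\psi^t$. It is therefore $\varphi_{ij}$. The current that it sends into $i$ is $\sum_yW_{iy}h_j(y)=\omega$, and $\psi^t(i)\psi^t(j)=1$.
\end{proof}

\begin{lem}\label{lem:basic}
Let $i\neq j$ and let $o$ be any root.
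\begin{enumerate}
\item[(a)] Under $\bP_o$, the variable $\omega_{ij}\big(\frac{\psi(i)}{\psi(j)}+\frac{\psi(j)}{\psi(i)}-2\big)$ is independent of $\omega_{ij}$ and has the law of the square of a standard Gaussian. The law of $\omega_{ij}$ is the same under $\bP_i$ and $\bP_j$.
\item[(b)] $\frac1{12}\bE_i(e^{-\omega_{ij}})\leq\bE_o|\psi(i)-\psi(j)|\leq W_{ij}^{-1/2}$.
\item[(c)] $\bE_o\big((\psi(i)-\psi(j))^2\big)\leq W_{ij}^{-1}\,\bE_o(\psi(j)^2)$.
\item[(d)] $\bE_i\big(\psi(j)f(\psi(j))\big)=\bE_i\big(f(1/\psi(j))\big)$ for every $f\geq0$, and $\bE_i(\psi(j)^2)=1+\bE_i(1/\omega_{ij})$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s:=h_i(o)+h_j(o)$, so that $s=1$ if $o\in\{i,j\}$. The even part of $t\mapsto\psi^t(o)$ is $s\cosh(t/2)$. The substitution $z=2\sqrt\omega\sinh(t/2)$ turns $\pi_\omega(t)\cosh(t/2)\,\dd t$ into the standard Gaussian law, and $z^2=\omega(e^t+e^{-t}-2)$. Applying \eqref{eq:two} to $\psi(o)$ times a function of $(\omega_{ij},|u_i-u_j|)$ gives (a).

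The same substitution gives $\bE_o|\psi(i)-\psi(j)|=\E\big(2|z|/\sqrt{z^2+4\omega}\big)$, where $z$ is a standard Gaussian independent of $\omega$. This is at most $\E(\omega^{-1/2})$ and at least $2\,\Prob(|z|\geq2)\,\E((1+\omega)^{-1/2})$. Since $\Prob(|z|\geq2)>1/24$, we get (b).

For (c), note that $\psi^t(o)\psi^{-t}(o)\geq s^2$. This and the Cauchy--Schwarz inequality give, respectively,
\[
\int\pi_\omega\frac{4\sinh^2(t/2)}{\psi^t(o)}\,\dd t\leq\frac1{s\omega}
\qquad\text{and}\qquad
\int\pi_\omega\frac{e^t}{\psi^t(o)}\,\dd t\geq\frac{\left(\int\pi_\omega e^{t/2}\,\dd t\right)^2}{\int\pi_\omega\psi^t(o)\,\dd t}=\frac1s .
\]
Now apply \eqref{eq:two} to $(\psi(i)-\psi(j))^2/\psi(o)$ and to $\psi(j)^2/\psi(o)$.

The first identity in (d) holds because $\pi_\omega$ is even. It gives $\bE_i(\psi(j)^2)=\bE_i(1/\psi(j))$, and the second identity then follows from (a).
\end{proof}

We will often use the following consequence of (a): for every root $o$ and every $q>0$,
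\begin{equation}\label{eq:gradient}
W_{ij}\geq b\quad\Longrightarrow\quad\bE_o\big(e^{q|u_i-u_j|}\big)\leq C(q,b).
\end{equation}

\subsection{Varying one weight}

Fix a root $\delta$. For an edge $e=\{i,j\}$ and a vertex $x$, let
\[
J_e(x):=\varphi_{ij}(x)-\varphi_{ij}(\delta)\in[-1,1].
\]
Its sign depends on the order of $i$ and $j$, and will play no role. The next lemma is a quantitative, infinitesimal version of the monotonicity of \cite{P}. See also \cite{HZ} for a proof of that monotonicity by integration by parts.

\begin{lem}\label{lem:deriv}
Let $\mu$ be a probability measure on $V$, let $Z:=\sum_x\mu(x)\psi(x)$ and let $F(W):=\bE_\delta^W\sqrt Z$. For every edge $e$,
\[
0\leq W_e\frac{\partial F}{\partial W_e}\leq\frac12\,\bE_\delta^W\Big(\sqrt Z\max_{x:\,\mu(x)>0}J_e(x)^2\Big).
\]
\end{lem}

\begin{proof}
The function $F$ is smooth, by \eqref{eq:density}. Apply Lemma \ref{lem:two} to the endpoints of $e$. Put $A_1(t):=\sum_x\mu(x)\psi^t(x)$, $A_2(t):=\psi^t(\delta)$ and $\phi:=\sqrt{A_1A_2}$, so that $F=\E\int\pi_\omega\phi$. Since $A_k''=A_k/4$,
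\[
\frac\phi4-\phi''=\frac\phi4\,\bar J^{\,2},\qquad\text{where }\bar J:=\frac{A_1'}{A_1}-\frac{A_2'}{A_2}.
\]
We have $\partial_t\log\psi^t(x)=\varphi_{ij}(x)-\frac12$. Hence $\bar J$ is the average of $J_e(x)$ with weights $\mu(x)\psi^t(x)/A_1(t)$.

Now define
\[
\lambda_w(t):=\frac{\cosh(t/2)}w\int_t^\infty\frac{\sinh(s/2)}{\cosh^2(s/2)}\,\pi_w(s)\,\dd s .
\]
The integrand is odd, so $\lambda_w$ is even. For $t\geq0$, bounding $\pi_w(s)$ by $\pi_w(t)$ gives $0\leq\lambda_w\leq2\pi_w/w$. Differentiating twice,
\[
\frac{\lambda_w}4-\lambda_w''=\frac{\big(\sinh(t/2)\,\pi_w\big)'}{w\cosh(t/2)}=\Big(\frac1{2w}-(\cosh t-1)\Big)\pi_w=\partial_w\pi_w .
\]
The functions $\lambda_w$ and $\lambda_w'$ decay faster than any exponential, so we can integrate by parts twice:
\[
0\leq\partial_w\int\pi_w\phi=\frac14\int\lambda_w\,\phi\,\bar J^{\,2}\leq\frac1{2w}\int\pi_w\,\phi\,\bar J^{\,2}.
\]
For $w\geq W_e/2$, the right-hand side is at most $(A_1(0)+A_2(0))/W_e$, which is integrable. We may therefore differentiate under $\E$. It remains to use $\omega\geq W_e$ and \eqref{eq:two}.
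\end{proof}

\section{The doubling argument}

\subsection{Local times}

Start the VRJP at a vertex $x\neq\delta$. Let $\tau$ be the hitting time of $\delta$, and let $\sigma_t:=\inf\{s:L_x(s)>t\}$ for $t\geq1$. Almost surely, $\sigma_t$ is finite and the process is at $x$ at that time.

\begin{lem}\label{lem:local}
\textup{(a)} We have $\Prob(\sigma_t<\tau)=\bE_\delta\big(e^{-(t-1)\omega_{x\delta}}\big)$.

\textup{(b)} Suppose that $y$ is joined to $x$ by a path of at most $n$ edges, each of weight at least $b$. Then for all $q,M>0$ and $t\geq2$,
\[
\Prob\big(L_y(\sigma_t)\leq M\big)\leq C(n,b,q,M)\,t^{-q}.
\]
\end{lem}

\begin{proof}
We use the mixture under $\bP_x$. In the new time scale, $\sigma_t$ is the moment at which the time spent at $x$ reaches $t^2-1$. Given $\psi$, the excursions from $x$ that hit a vertex $y\neq x$ occur at rate $\cC(x,y)/2$ per unit of time spent at $x$.

(a) The probability is therefore $\bE_x\big(\exp(-\frac{t^2-1}2\,\omega_{x\delta}\,\psi(\delta))\big)$. By Lemma \ref{lem:two}, given $\omega_{x\delta}=w$, the variable $\psi(\delta)$ is inverse Gaussian with mean $1$ and shape $w$. Its Laplace transform at $\lambda$ is $\exp\big(w-w\sqrt{1+2\lambda/w}\big)$. We obtain $\bE_x(e^{-(t-1)\omega_{x\delta}})$, and Lemma \ref{lem:basic}(a) lets us move the root to $\delta$.

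(b) The case $y=x$ is trivial. Otherwise, each excursion that hits $y$ spends there an exponential time with parameter $\cC(x,y)/(2\psi(y)^2)$. Thus $L_y(\sigma_t)^2-1$ is a compound Poisson variable given $\psi$, and
\[
\E\Big(e^{-(L_y(\sigma_t)^2-1)/2}\,\Big|\,\psi\Big)=\exp\Big(-\frac{t^2-1}{2R}\Big),\qquad\text{where } R:=\frac1{\cC(x,y)}+\frac1{\psi(y)^2}.
\]
Hence the probability in (b) is at most $C(q,M)\,t^{-q}\,\bE_x(R^{q/2})$. Bounding the effective resistance by that of the path gives $R\leq(1+n/b)\prod e^{2|u_i-u_j|}$, where the product is over the edges $\{i,j\}$ of the path. We conclude with H\"older's inequality and \eqref{eq:gradient}.
\end{proof}

The next lemma is the usual Markov property of the pair $(Y,L)$ (see \cite{ST,BHS}), combined with the conjugacy of the Gamma laws. When there are parallel edges, the trajectory records which edge is used.

\begin{lem}\label{lem:restart}
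Suppose that the weights are independent and that each is deterministic or $\mathrm{Gamma}(a,1)$. Let $\cF$ be generated by the trajectory up to time $\sigma_t$, and put
\[
W'_e:=W_e\,L_i(\sigma_t)\,L_j(\sigma_t)\qquad\text{for }e=\{i,j\}.
\]
Given $\cF$, the $W'_e$ are independent, and the conditional law of $W'_e$ stochastically dominates the unconditioned law of $W_e$. Given $\cF$ and $W'$, the process after $\sigma_t$ is a time change of a VRJP started at $x$, with weights $W'$ and local times $L'_y=L_y/L_y(\sigma_t)$.
\end{lem}

\begin{proof}
The intensity of jumps from $i$ along $e=\{i,j\}$ is $W_eL_j\,\dd L_i=W'_eL'_j\,\dd L'_i$, which proves the last claim. The total intensity accumulated by $e$, in both directions and up to time $\sigma_t$, is $W'_e-W_e$. As a function of $W$, the likelihood of the trajectory is thus proportional to $\prod_eW_e^{n_e}e^{-(W'_e-W_e)}$, where $n_e$ is the number of crossings of $e$. By Bayes' formula, given $\cF$, the $W'_e$ that come from Gamma weights are independent with laws $\mathrm{Gamma}(a+n_e,1)$. For the other edges, $W'_e$ is $\cF$-measurable and $W'_e\geq W_e$.
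\end{proof}

\subsection{A criterion for moments}

Restarting at a stopping time was used to obtain moments of order slightly larger than $1$ by Junk \cite{J} for directed polymers, and then in \cite{BLPS} for the VRJP on a half-space. These works restart the martingale. We restart the walk, because it then benefits from the weights that it has built up.

For $p\geq1$, let $\alpha_p:=2^{-p-2}/12$.

\begin{prop}\label{prop:doubling}
Let $B$ be a connected set of at most $n$ vertices, with $x\in B$ and $\delta\notin B$. Let the weights be as in Lemma \ref{lem:restart}, and suppose that those of the edges meeting $B$ are deterministic and at least $b$. Let $W^K$ be obtained from $W$ by giving the weight $K$ to every edge meeting $B$. If
\begin{equation}\label{eq:criterion}
\E\,\bE_\delta^{W^K}|\psi(x)-1|\leq\alpha_p,
\end{equation}
then $\E\,\bE_\delta^W\big(\psi(x)^p+\psi(x)^{-p}\big)\leq C(p,n,b,K)$.
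\end{prop}

\begin{proof}
Let $q:=p+1$ and $g(t):=\Prob(\sigma_t<\tau)$, where the probability is averaged over the weights. For $t\geq2$, let $A_t$ be the event that $L_y(\sigma_t)>K/b$ for every $y\in B$. By Lemma \ref{lem:local}(b), $\Prob(A_t^c)\leq Ct^{-q}$.

On $A_t$, every edge meeting $B$ satisfies $W'_e\geq K$. By Lemma \ref{lem:restart}, the conditional law of $W'$ then dominates the law of $W^K$. We apply in turn Lemmas \ref{lem:restart} and \ref{lem:local}(a), Lemma \ref{lem:basic}(b) and monotonicity. On $A_t\cap\{\sigma_t<\tau\}$, this gives
\[
\Prob(\sigma_{2t}<\tau\mid\cF)=\E\Big(\bE_\delta^{W'}(e^{-\omega_{x\delta}})\,\Big|\,\cF\Big)\leq12\,\E\Big(\bE_\delta^{W'}|\psi(x)-1|\,\Big|\,\cF\Big)\leq12\alpha_p=2^{-q-1}.
\]
Therefore
\[
g(2t)\leq2^{-q-1}g(t)+Ct^{-q}\qquad\text{for }t\geq2 .
\]
The numbers $g_k:=2^{kq}g(2^k)$ satisfy $g_{k+1}\leq g_k/2+C$, so they are bounded. As $g$ is non-increasing, $g(t)\leq Ct^{-q}$ for all $t\geq1$. Using Lemma \ref{lem:local}(a) again,
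\[
\E\,\bE_\delta^W\big(\omega_{x\delta}^{-p}\big)=\frac1{\Gamma(p)}\int_0^\infty s^{p-1}g(1+s)\,\dd s\leq C .
\]
Finally, by Lemma \ref{lem:basic}(a), $\psi(x)+1/\psi(x)$ has the law of $2+z^2/\omega_{x\delta}$, where $z$ is an independent standard Gaussian.
\end{proof}

\section{Main theorem}

In this section we work on the wired graph of a box $\Lambda\subset\Z^d$. The conductances $c_{xy}=W_{xy}\psi_\Lambda(x)\psi_\Lambda(y)$ are defined on all edges of $\Z^d$.

\subsection{Moments}

\begin{proof}[Proof of Theorem \ref{th:main}(i)]
Set $\eps_p:=(\alpha_p/4)^2$. We may assume that $x\in\Lambda$. Let $B:=B_m(x)\cap\Lambda$, which is connected, and let $Z:=Z_{\Lambda,m}(x)$. We check \eqref{eq:criterion}.

Every $y\in B_m(x)$ is joined to $x$ by a path of at most $dm$ edges in $B_m(x)$. Each of these edges meets $B$ or has both endpoints outside $\Lambda$. By Lemma \ref{lem:basic}(b),
\[
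\bE_\delta^{W^K}|\psi(x)-Z|\leq dm\,K^{-1/2}.
\]
We always have $\bE_\delta^{W^K}|Z-1|\leq2$, and $W^K\geq W$ unless some edge meeting $B$ has weight larger than $K$. By monotonicity,
\[
\E_a\,\bE_\delta^{W^K}|Z-1|\leq\E_a|Z-1|+4d(2m+1)^d\,\Prob_a(W_e>K).
\]
By the Cauchy--Schwarz inequality, $\E_a|Z-1|\leq2\sqrt{\kappa_{\Lambda,m}(a)}\leq\alpha_p/2$. So \eqref{eq:criterion} holds for some $K=K(d,I,m,p)$.

The left-hand side of \eqref{eq:criterion} does not involve the original weights of the edges meeting $B$. We condition on these weights. They are at least $b$ when $x$ is good, and Proposition \ref{prop:doubling} gives the result.
\end{proof}

If $e=\{i,j\}$ and $i$ is good, then $W_e\geq b$ and $c_e=\psi_\Lambda(i)^2\,W_e\,e^{u_j-u_i}$. By the Cauchy--Schwarz inequality and \eqref{eq:gradient}, we deduce that for every $k\geq1$,
\begin{equation}\label{eq:cmoments}
\kappa_{\Lambda,m}(a)\leq\eps_{4k}\quad\Longrightarrow\quad\E_a\big((c_e^k+c_e^{-k})\,1_{e\text{ has a good endpoint}}\big)\leq C(d,I,m,b,k).
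\end{equation}

\subsection{An estimate on electrical networks}\label{sec:network}

We first explain how to go around bad vertices. Two vertices are $*$-adjacent if they are at distance $1$ in the sup norm. Let $\cK$ be a finite $*$-connected set. Its \emph{filling} $D(\cK)$ is the complement of the infinite nearest-neighbour component of $\Z^d\setminus\cK$. Its \emph{shell} $\Sigma(\cK)$ is the set of vertices outside $D(\cK)$ that are $*$-adjacent to $\cK$. Every edge leaving the filling ends in the shell. The shell is connected for the nearest-neighbour relation \cite[Theorem 3]{T}.

For an edge $e$, consider the set made of the bad vertices and the two endpoints of $e$, and let $\cK_e$ be its $*$-connected component containing $e$. Put $r_e:=1+\operatorname{diam}\cK_e$. When $r_e$ is finite, put $D_e:=D(\cK_e)$ and $\Sigma_e:=\Sigma(\cK_e)$. All vertices of $\Sigma_e$ are good, and $D_e\cup\Sigma_e$ lies within distance $r_e$ of each endpoint of $e$.

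Vertices at mutual distances at least $2m+2$ are good or bad independently. The probability of being bad tends to $0$ with $b$, uniformly in $a\in I$. There are at most $3^{dn}$ self-avoiding $*$-paths with $n$ vertices from a given point, and each contains at least $n/(4m+3)^d$ vertices at such mutual distances. Hence there is $b_0=b_0(d,I,m)>0$ such that
\begin{equation}\label{eq:peierls}
\Prob_a(r_e\geq n)\leq Ce^{-n}\qquad\text{for all }b\leq b_0,\ a\in I\text{ and }n\geq0 .
\end{equation}

The next lemma is deterministic, and it is where we use $d\geq3$. Given a vertex $o$, write $\br e:=1+\dist(o,e)$.

\begin{lem}\label{lem:network}
Let $\gamma:=1/(16d+16)$. There are $N$ and $C$, depending only on $d$, with the following property. Let $\Lambda$ be a box, $o\in\Lambda$, $M\geq1$ and $\rho_e:=M\br e^\gamma$. Consider positive conductances on $\Z^d$ and a partition of $\Z^d$ into good and bad vertices. Suppose that $r_e\leq\rho_e$ for every edge, and that $\rho_e^{-1}\leq c_e\leq\rho_e$ for every edge with a good endpoint. Then, on the wired graph,
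\[
\sum_{e\text{ meeting }\Lambda}\rho_e\,J_e(o)^2\leq CM^N .
\]
\end{lem}

\begin{proof}
Take $o=0$ and let $\cL f(y):=\sum_zc_{yz}(f(y)-f(z))$. Let $v\geq0$ be the function that vanishes outside $\Lambda$ and satisfies $\cL v=1_{\{0\}}$ on $\Lambda$. For a set $S$, let $\cE_S(f):=\sum_{e\subset S}c_e(\nabla_ef)^2$, and let $\cE:=\cE_{\Z^d}$. Summation by parts gives, for $t\geq0$,
\begin{equation}\label{eq:energy}
\cE(v\wedge t)\leq\sum_ec_e\,\nabla_e(v\wedge t)\,\nabla_ev=v(0)\wedge t\leq t .
\end{equation}

Call $e$ \emph{far} if $\br e\geq R_0:=64M^2$. For a far edge, $\rho_e\leq\br e/8$, so $D_e\cup\Sigma_e$ is contained in $\{y:|y|\geq\br e/2\}$. This set has at most $C\rho_e^d$ vertices, and each of its edges $e'$ satisfies $\rho_e/2\leq\rho_{e'}\leq2\rho_e$. In particular, a given edge $e'$ lies in $\Sigma_e$ for at most $C\rho_{e'}^d$ far edges $e$.

\medskip\noindent\emph{Step 1: local bounds.} Let $e=\{i,j\}$ be far. The function $v$ is harmonic on $D_e\cap\Lambda$ and zero outside $\Lambda$. If $D_e\not\subset\Lambda$, then $\Sigma_e$ contains a vertex outside $\Lambda$, because $\Z^d\setminus\Lambda$ is infinite and connected. By the maximum principle, the values of $v$ on $D_e$ therefore lie between its extreme values on $\Sigma_e$. The same is true of $f=v\wedge t$, for any $t\in[0,\infty]$. Since $\Sigma_e$ is connected and made of good vertices,
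\begin{equation}\label{eq:osc}
\Big(\osc_{D_e\cup\Sigma_e}f\Big)^2\leq\Big(\sum_{e'\subset\Sigma_e}|\nabla_{e'}f|\Big)^2\leq C\rho_e^{d+1}\,\cE_{\Sigma_e}(f).
\end{equation}

Suppose now that $e$ meets $\Lambda$, and extend $J_e$ by $0$ outside $\Lambda$. Then $\cL J_e=0$ on $\Lambda\setminus\{i,j\}$. Summing $J_e\,\cL v-v\,\cL J_e$ over $\Z^d\setminus D_e$, we get
\[
J_e(0)=\sum_{y\notin D_e,\ z\in D_e}c_{yz}\big(v(y)J_e(z)-J_e(y)v(z)\big).
\]
If $D_e\not\subset\Lambda$, then $v$ vanishes at some point of $D_e$. If $D_e\subset\Lambda$, the flux of $J_e$ out of $D_e$ is $\cL J_e(i)+\cL J_e(j)=0$, so we may replace $v$ by $v-v(i)$ in the sum. In both cases each bracket is bounded by $2\osc_{D_e\cup\Sigma_e}v$. Each edge in the sum has a good endpoint, so their total conductance is at most $C\rho_e^{d+1}$. With \eqref{eq:osc}, this gives
\begin{equation}\label{eq:J}
J_e(0)^2\leq C\rho_e^{3d+3}\,\cE_{\Sigma_e}(v).
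\end{equation}

\medskip\noindent\emph{Step 2: decay of the potential.} Let $R_1:=C_1R_0^d$, with $C_1=C_1(d)$ large. Let $R\geq R_1$ be a power of two, and let $t_R:=\max_{|y|\geq R}v(y)$. We claim that
\begin{equation}\label{eq:decay}
t_R\leq CM^{2d+1}R^{-1/2}.
\end{equation}
Assume that $t_R>0$, and let $f:=v\wedge t_R$. By the maximum principle, every connected component of $\{v\geq t_R\}$ contains $0$. So for $R/2<k\leq R$ there is a vertex $x_k$ with $|x_k|=k$ and $f(x_k)=t_R$.

Let $G$ be the Green function of $\Z^d$ with unit conductances. As $f$ has finite support, $f(x)=\sum_e\nabla_ef\,\nabla_eG(x,\cdot)$. Moreover $|\nabla_eG(x,\cdot)|\leq C(1+\dist(x,e))^{1-d}$, see \cite[Section 4.3]{LL}. Averaging over the points $x_k$,
\begin{equation}\label{eq:repr}
t_R\leq\sum_e|\nabla_ef|\,\zeta_e,\qquad\text{where }\zeta_e:=\frac CR\sum_{R/2<k\leq R}(1+\dist(x_k,e))^{1-d}.
\end{equation}
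The edges that are not far contribute at most $CR_0^dR^{1-d}t_R$, which is less than $t_R/2$ if $C_1$ is large. For the far edges, \eqref{eq:osc} and \eqref{eq:energy} give
\[
\sum_{e\text{ far}}\rho_e^{-2d-1}(\nabla_ef)^2\leq C\sum_{e\text{ far}}\rho_e^{-d}\,\cE_{\Sigma_e}(f)\leq C\,\cE(f)\leq Ct_R .
\]
Applying the Cauchy--Schwarz inequality to \eqref{eq:repr}, and using $(2d+1)\gamma\leq1/4$, we obtain
\[
t_R\leq C\sum_e\rho_e^{2d+1}\zeta_e^2\leq CM^{2d+1}\sum_e\br e^{1/4}\zeta_e^2 .
\]
Since $d\geq3$ and $|x_k-x_l|\geq|k-l|$,
\[
\sum_e\zeta_e^2\leq\frac C{R^2}\sum_{k,l}(1+|x_k-x_l|)^{2-d}\leq\frac{C\log R}R .
\]
For $\br e>2R$ we also have $\zeta_e\leq C\br e^{1-d}$. Splitting the sum at $\br e=2R$ gives $\sum_e\br e^{1/4}\zeta_e^2\leq CR^{-3/4}\log R$, and \eqref{eq:decay} follows.

\medskip\noindent\emph{Step 3: summation.} If $2R\leq\br e<4R$, then $v=v\wedge t_R$ on $\Sigma_e$. By \eqref{eq:J}, \eqref{eq:energy} and \eqref{eq:decay},
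\[
\sum_{2R\leq\br e<4R}\rho_eJ_e(0)^2\leq C(MR^\gamma)^{4d+4}\,t_R\leq CM^{6d+5}R^{-1/4}.
\]
We sum this over the powers of two $R\geq R_1$. The remaining edges have $\br e<4R_1$. Since $|J_e|\leq1$, they contribute at most $CMR_1^{d+1}$, which is a constant times a power of $M$.
\end{proof}

\subsection{The derivative}

\begin{proof}[Proof of Theorem \ref{th:main}(ii)]
Fix an integer $k\geq\max(2N,(d+1)/\gamma)$. Set $\eps_*:=\eps_{4k}$ and $b:=b_0(d,I,m)$. Write $Z=Z_{\Lambda,m}(x)$ and $F(W)=\bE_\delta^W\sqrt Z$. We first show that
\begin{equation}\label{eq:da}
\Big|\frac{\dd}{\dd a}\E_a(F)\Big|\leq C(I)\sum_e\E_a\Big((1+|\log W_e|)\,W_e\frac{\partial F}{\partial W_e}\Big),
\end{equation}
where the sum is over the edges meeting $\Lambda$. In case (V) this is the chain rule.

In case (E), let $f_a$ be the $\mathrm{Gamma}(a,1)$ density, and let
\[
\ell_a(w):=\int_w^\infty\partial_af_a(s)\,\dd s=-\int_0^w\partial_af_a(s)\,\dd s .
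\]
We have $|\partial_af_a(s)|\leq C(1+|\log s|)f_a(s)$. Using the first expression for $w\geq1$ and the second for $w\leq1$, we get $|\ell_a(w)|\leq Cw(1+|\log w|)f_a(w)$. As $F$ is bounded, an integration by parts in the variable $w=W_e$ gives $\int F\,\partial_af_a\,\dd w=\int\ell_a\,\partial_wF\,\dd w$. Summing over $e$ proves \eqref{eq:da}.

Next, let
\[
\Theta_e:=r_e+|\log W_e|+(c_e+c_e^{-1})\,1_{e\text{ has a good endpoint}} .
\]
By \eqref{eq:cmoments} and \eqref{eq:peierls}, $\E_a(\Theta_e^k)\leq C(d,I,m)$. For $o\in\Lambda$, let $M_o:=\sup_e\Theta_e\br e^{-\gamma}$, where $\br e$ is measured from $o$. Then $M_o\geq1$ and
\[
\E_a(M_o^k)\leq\sum_e\br e^{-k\gamma}\,\E_a(\Theta_e^k)\leq C(d,I,m).
\]
Lemma \ref{lem:network} applies with $M=M_o$, and $1+|\log W_e|\leq\rho_e$. Combining it with \eqref{eq:da} and Lemma \ref{lem:deriv}, we get
\[
\Big|\frac{\dd}{\dd a}\E_a(F)\Big|\leq C\sum_{o\in B_m(x)\cap\Lambda}\E_a\big(\sqrt Z\,M_o^N\big).
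\]
Since $\E_a(Z)=1$ and $2N\leq k$, the Cauchy--Schwarz inequality bounds this by $C(d,I,m)$.
\end{proof}

\section{Proofs of theorems \ref{th:crit} and \ref{th:moments}}

\subsection{Proof of theorem \ref{th:crit}}

We say that $a$ is transient, in case (V) or (E), if the corresponding walk is a.s.\ transient. By \eqref{eq:laplace}, the field $(W,\beta)$ has a finite range of dependence. The field $\psi$ is an equivariant function of it, so $(W,\psi)$ is stationary and ergodic under translations. The uniform integrability in the next lemma is due to Rapenne \cite{Rap} for the VRJP.

\begin{lem}\label{lem:start}
If $a$ is transient, then $\psi_\Lambda(x)=\E_a(\psi(x)\mid W,\beta_\Lambda)$ for every finite connected $\Lambda$. Moreover
\[
\lim_{m\to\infty}\ \sup_{\Lambda\text{ box}}\ \kappa_{\Lambda,m}(a)=0 .
\]
\end{lem}

\begin{proof}
Take an exhaustion $(\Lambda_n)$ that starts with $\Lambda$. By Lemma \ref{lem:basic}(d),
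\[
\E_a\big(\psi_{\Lambda_n}(x)1_{\psi_{\Lambda_n}(x)>t}\big)=\Prob_a\big(\psi_{\Lambda_n}(x)<1/t\big).
\]
This tends to $0$ as $t\to\infty$, uniformly in $n$, because $\inf_n\psi_{\Lambda_n}(x)>0$ almost surely. The martingale is thus uniformly integrable, which gives the first claim and $\E_a(\psi(x))=1$. Using $(\sqrt z-1)^2\leq|z-1|$, Jensen's inequality and stationarity,
\[
\kappa_{\Lambda,m}(a)\leq\E_a\Big|\frac1{(2m+1)^d}\sum_{y\in B_m(0)}\psi(y)-1\Big| .
\]
The right-hand side tends to $0$ by the ergodic theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:crit}]
By the $0$--$1$ law, it is enough to show that if $a$ is transient, then some $a'<a$ is also transient. Choose $m$ such that $\kappa_{\Lambda,m}(a)\leq\eps_*/2$ for every box $\Lambda$. Let $C_*$ be the constant of Theorem \ref{th:main}(ii) for $I=[a/2,a]$, and let
\[
a':=\max\Big(\frac a2,\ a-\frac{\eps_*}{8C_*}\Big).
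\]

Fix $\Lambda$. As a function of the parameter, $\kappa_{\Lambda,m}$ is the maximum of finitely many smooth functions of the form $2-2\,\E\sqrt{Z_{\Lambda,m}(x)}$. Suppose that it takes the value $\eps_*$ on $[a',a]$, and let $a''$ be the largest point where it does. Theorem \ref{th:main}(ii) applies throughout $[a'',a]$, so
\[
\eps_*=\kappa_{\Lambda,m}(a'')\leq\frac{\eps_*}2+2C_*(a-a'')\leq\frac{3\eps_*}4 ,
\]
which is absurd. Hence $\kappa_{\Lambda,m}(a')<\eps_*<1$ for every box $\Lambda$.

If $a'$ were not transient, $Z_{\Lambda,m}(0)$ would tend to $0$ almost surely as $\Lambda\uparrow\Z^d$. Fatou's lemma would then give $\liminf_\Lambda\kappa_{\Lambda,m}(a')\geq1$. So $a'$ is transient.
\end{proof}

The transition is therefore continuous, in the following sense. The function $a\mapsto\E_a\sqrt{\psi(0)}=\inf_\Lambda\E_a\sqrt{\psi_\Lambda(0)}$ is upper semi-continuous and vanishes at the critical weight. Hence $\psi(0)$ tends to $0$ in law as the weight decreases to its critical value.

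\subsection{Proof of theorem \ref{th:moments}}

\begin{proof}
We check \eqref{eq:criterion} without using ergodicity. Write $\psi_n:=\psi_{\Lambda_n}(x)$ and $\cF_n:=\sigma(\beta_{\Lambda_n})$. By Jensen's inequality, the expectation to be bounded is non-decreasing in $n$, so we only need to consider large $n$.

The variables $\Delta_m:=(1-\psi(x)/\psi_m)_+$ are bounded and converge a.s.\ to $1_{\psi(x)=0}$. By dominated convergence for conditional expectations, $\E(\Delta_m\mid\cF_m)$ has the same limit. As $\Prob(\psi(x)>0)>0$, there is $m$ such that $x\in\Lambda_m$ and $\E(\Delta_m\mid\cF_m)\leq\alpha_p/4$ with positive probability. The sequence $(1-\psi_n/\psi_m)_+$, $n\geq m$, is a bounded submartingale. On that event we therefore have, for every $n\geq m$,
\begin{equation}\label{eq:cond}
\E\big(|\psi_n/\psi_m-1|\ \big|\ \cF_m\big)=2\,\E\big((1-\psi_n/\psi_m)_+\ \big|\ \cF_m\big)\leq\alpha_p/2 .
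\end{equation}

Let $B:=\Lambda_m$ and let $S$ be its outer vertex boundary. We consider only those $n$ for which $S\subset\Lambda_n$. Fix one realization of $\beta_B$ for which \eqref{eq:cond} holds, and eliminate $B$. This produces finite weights $\check W^0$ between the vertices of $S$, and a probability measure $\mu$ on $S$ such that $\psi_n/\psi_m=\sum_y\mu(y)\psi_{\Lambda_n}(y)$. Neither depends on $n$. Write $Z:=\sum_y\mu(y)\psi(y)$. On the vertex set $(\Lambda_n\setminus B)\cup\{\delta\}$, the bound \eqref{eq:cond} reads
\[
\bE_\delta^{W+\check W^0}|Z-1|\leq\alpha_p/2 .
\]

Now eliminate $B$ from the wired graph with weights $W^K$. This produces random weights $\check W^K$ on $S$, whose law does not depend on $n$. Two distinct vertices $y,z\in S$ are joined by a path $y,v_1,\dots,v_l,z$ with all the $v_k$ in $B$. Keeping only this path in the Neumann series of $H_{BB}^{-1}$, we get
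\[
\check W^K_{yz}\geq K\prod_{k=1}^l\frac K{2\beta_{v_k}} .
\]
By \eqref{eq:laplace}, $2\beta_v$ has mean $1+K\deg(v)$ for $v\in B$. Hence $\check W^K_{yz}$ tends to infinity in probability as $K\to\infty$. By Lemma \ref{lem:basic}(b) and monotonicity,
\begin{align*}
\bE_\delta^{W^K}|\psi(x)-1|&\leq\bE_\delta^{W^K}|\psi(x)-Z|+\bE_\delta^{W^K}|Z-1|\\
&\leq\frac{|B|}{\sqrt K}+\frac{\alpha_p}2+2\,\Prob\big(\check W^K_{yz}<\check W^0_{yz}\text{ for some }y\neq z\big).
\end{align*}
For $K$ large this is at most $\alpha_p$, uniformly in $n$. Proposition \ref{prop:doubling} concludes the proof.
\end{proof}

\section{Proofs of theorems \ref{th:vrjp} and \ref{th:errw}}

\subsection{Preliminaries}

We fix a transient $a$, in case (V) or (E), and drop it from the notation. From now on $c_{xy}:=W_{xy}\psi(x)\psi(y)$ and $c(x):=\sum_yc_{xy}$. We write $P_x^c$ for the law of the random walk with conductances $c$ started at $x$. By Lemma \ref{lem:start}, Theorem \ref{th:main}(i), \eqref{eq:cmoments} and Fatou's lemma, for every $k\geq1$ there is $m$ such that, for every $b>0$,
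\begin{equation}\label{eq:infinite}
\E\big(\psi(0)^k\,1_{0\text{ good}}\big)<\infty\qquad\text{and}\qquad\E\big((c_e^k+c_e^{-k})\,1_{e\text{ has a good endpoint}}\big)<\infty .
\end{equation}

\begin{lem}\label{lem:law}
The walk $X$ of Theorem \ref{th:vrjp} or \ref{th:errw}, started at $0$, has law $\E\big(\psi(0)P_0^c(\,\cdot\,)\big)$.
\end{lem}

\begin{proof}
Let $A$ be an event that depends on finitely many steps. For a large box $\Lambda$, the probability of $A$ given $W$ can be computed on the wired graph. By the mixture and the change of root, it equals $\bE_0(P_0^c(A))=\bE_\delta(\psi(0)P_0^c(A))$. We average over $W$ and let $\Lambda\uparrow\Z^d$. The limit is justified because $\psi_\Lambda$ converges a.s.\ to a positive field and $\psi_\Lambda(0)$ converges in $L^1$.
\end{proof}

\begin{lem}\label{lem:mean}
In case \textup{(V)}, $\E(c_e)<\infty$. In case \textup{(E)}, $\E(c_e)<\infty$ if and only if $a>1/(4d-2)$.
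\end{lem}

\begin{proof}
Case (V) follows from \eqref{eq:infinite} with $b\leq a$. Consider case (E). Put $\nu:=4d-2$, and let $\|\cdot\|$ be the $L^2$ norm conditionally on $W$. In Lemma \ref{lem:basic}(c) we can pass to the limit, using Fatou's lemma on the left and Jensen's inequality on the right. For every edge $e=\{i,j\}$, this gives
\begin{equation}\label{eq:harnack}
\|\psi(i)-\psi(j)\|\leq W_e^{-1/2}\|\psi(j)\|,\qquad\text{and so}\qquad\|\psi(i)\|\leq(1+W_e^{-1/2})\|\psi(j)\| .
\end{equation}
These norms are a.s.\ finite at good vertices by \eqref{eq:infinite}, hence everywhere. We now fix $e=\{i,j\}$.

\medskip
Suppose that $\nu a\leq1$. Let $s$ be the total weight of the $\nu$ other edges meeting $\{i,j\}$. On the wired graph of $\{i,j\}$ we have $\omega_{j\delta}=W_{j\delta}+W_eW_{i\delta}/(2\beta_i)$. Given $W$, the variable $1/(2\beta_i)$ has mean $1/(W_e+W_{i\delta})$ \cite[Proposition 1]{SZ}, so $\omega_{j\delta}$ has mean at most $s$. By Lemma \ref{lem:basic}(d) and Jensen's inequality,
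\[
\|\psi(j)\|^2\geq\|\psi_{\{i,j\}}(j)\|^2\geq1/s .
\]
On the event $\{W_e\geq4\}$, \eqref{eq:harnack} gives $\E(\psi(i)\psi(j)\mid W)\geq\frac12\|\psi(j)\|^2$. Hence $\E(c_e)\geq2\,\Prob(W_e\geq4)\,\E(1/s)$. This is infinite, since $s$ has law $\mathrm{Gamma}(\nu a,1)$.

\medskip
Suppose that $\nu a>1$. Choose $r\in(1,\nu a)$, define $p$ by $1/r+3/p=1$, and choose $m$ such that \eqref{eq:infinite} holds with $k=2p$. Consider the $\nu$ straight half-lines that start at $i$ or at $j$ and do not use $e$. They are edge-disjoint. Let $y_{1,n},\dots,y_{\nu,n}$ be the vertices reached after $n$ steps along them, and let $T$ be the first $n\geq1$ for which all these vertices are good. Let
\[
\Xi_n:=\prod_{e'}\big(1+W_{e'}^{-1/2}\big)^{2/\nu},
\]
where the product is over the first $n$ edges of all the half-lines. We apply \eqref{eq:harnack} to $e$, then along each half-line, and take the geometric mean of the $\nu$ bounds. For every $n$,
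\[
\E(c_e\mid W)\leq\big(W_e+\sqrt{W_e}\big)\min\big(\|\psi(i)\|,\|\psi(j)\|\big)^2\leq\big(W_e+\sqrt{W_e}\big)\,\Xi_n\sum_{l=1}^\nu\|\psi(y_{l,n})\|^2 .
\]
Since $r/\nu<a$, we have $\E(\Xi_n^r)^{1/r}=C_0^n$ for a finite $C_0$ that does not depend on $b$. We use the last display with $n=T$ and apply H\"older's inequality:
\[
\E(c_e)\leq C(b)\sum_{n\geq1}C_0^n\,\Prob(T=n)^{1/p}.
\]
Values of $n$ that differ by at least $2m+3$ involve disjoint sets of weights in the definition of $T$. Therefore
\[
\Prob(T\geq n)\leq\big(\nu\,\Prob(0\text{ is bad})\big)^{\lfloor(n-1)/(2m+3)\rfloor},
\]
and the series converges when $b$ is small enough.
\end{proof}

\subsection{The scaling limit}

As in \cite{SZ}, we use the invariance principle for reversible chains of \cite{DFGW}. We apply it to the walk observed on good vertices, which lets us treat the case $\E(c_e)=\infty$ at the same time.

\begin{proof}[Proof of Theorems \ref{th:vrjp} and \ref{th:errw}]
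Choose $m$ such that \eqref{eq:infinite} holds with $k=2$. Call a vertex \emph{free} if it does not belong to the filling of any $*$-connected component of bad vertices. By the path counting of Section \ref{sec:network}, we can choose $b$ so small that \eqref{eq:peierls} holds and that $0$ is free with probability at least $3/4$. Write $\eta:=(W,\psi)$ for the environment and $\theta_x$ for the translations. Let
\[
\bar c:=\E\big(c(0)1_{0\text{ good}}\big)\in(0,\infty),\qquad\dd Q:=\bar c^{\,-1}\,c(0)\,1_{0\text{ good}}\,\dd\Prob .
\]
In Steps 1 to 3, the environment has law $Q$ and $X$ has conditional law $P_0^c$. We write $E_Q$ for the joint expectation.

\medskip\noindent\emph{Step 1: the walk on good vertices.} Let $0=T_0<T_1<\cdots$ be the times at which $X$ is at a good vertex. They are finite because the components of bad vertices are finite. The chain $\hat X_k:=X_{T_k}$ is irreducible on the good vertices, and reversible for the measure $c(\cdot)$. Hence $\eta_k:=\theta_{\hat X_k}\eta$ is a stationary, reversible and ergodic Markov chain. For $T_k\leq n\leq T_{k+1}$,
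\begin{equation}\label{eq:excursion}
|X_n-\hat X_k|\leq\max_{e\ni\hat X_k}r_e .
\end{equation}
The right-hand side is stationary in $k$. It is square integrable, by \eqref{eq:peierls} and \eqref{eq:infinite}.

The increments of $\hat X$ are therefore square integrable, and they are antisymmetric under time reversal. Under these assumptions, \cite[Theorem 2.1]{DFGW} states that the conditional law of $(\hat X_{\lfloor nt\rfloor}/\sqrt n)_{t\geq0}$ given $\eta$ converges, in $Q$-probability, to the law of a centred Brownian motion. By the symmetries of the lattice its covariance is $\hat\sigma^2\,\mathrm{Id}$. The formula for the covariance, in its variational form, reads
\[
\hat\sigma^2=\inf_{f\text{ bounded}}\mathcal Q(f),\qquad\mathcal Q(f):=E_Q\Big(\big(\hat X_1\cdot\mathbf e_1+f(\eta_1)-f(\eta_0)\big)^2\Big),
\]
where $\mathbf e_1$ is the first basis vector.

\medskip\noindent\emph{Step 2: $\hat\sigma>0$.} Fix a bounded $f$ and let $\chi(x):=x\cdot\mathbf e_1+f(\theta_x\eta)$. Call an edge good if both its endpoints are good. Keeping only one direct jump in $\mathcal Q(f)$ and using stationarity, we see that for every edge $e$,
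\begin{equation}\label{eq:variational}
\E\big(c_e(\nabla_e\chi)^2\,1_{e\text{ good}}\big)\leq\bar c\,\mathcal Q(f).
\end{equation}

With probability at least $1/2$, both $0$ and $n\mathbf e_1$ are free. On this event we join them by a path of good edges. We follow the segment from $0$ to $n\mathbf e_1$ until the next vertex is bad, and we let $\cK$ be the $*$-connected component of bad vertices containing it. The current vertex is joined to $0$ by good vertices, so it is outside $D(\cK)$ and belongs to $\Sigma(\cK)$. The vertex that follows the last visit of the segment to $D(\cK)$ also belongs to $\Sigma(\cK)$. We join these two vertices inside $\Sigma(\cK)$, and we continue in the same way.

Let $e(k):=\{k\mathbf e_1,(k+1)\mathbf e_1\}$. Every edge of the path lies within distance $r_{e(k)}$ of $k\mathbf e_1$ for some $0\leq k<n$. Since $\chi(n\mathbf e_1)-\chi(0)\geq n-2\sup|f|$,
\[
\frac{n-2\sup|f|}2\leq\sum_{k=0}^{n-1}\sum_e\E\Big(|\nabla_e\chi|\,1_{e\text{ good}}\,1_{r_{e(k)}\geq\dist(k\mathbf e_1,e)}\Big).
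\]
By H\"older's inequality and \eqref{eq:variational}, each term is at most
\[
\big(\bar c\,\mathcal Q(f)\big)^{1/2}\ \E\big(c_e^{-2}1_{e\text{ good}}\big)^{1/4}\ \Prob\big(r_{e(k)}\geq\dist(k\mathbf e_1,e)\big)^{1/4}.
\]
By \eqref{eq:peierls} and \eqref{eq:infinite}, the double sum is at most $Cn\sqrt{\mathcal Q(f)}$, where $C$ does not depend on $f$. Letting $n\to\infty$ gives $\mathcal Q(f)\geq1/(4C^2)$. Hence $\hat\sigma>0$.

\medskip\noindent\emph{Step 3: the time change.} By reversibility and stationarity, for every $k\geq0$,
\[
\E\big(c(0)P_0^c(X_0\text{ good};\ X_1,\dots,X_k\text{ bad})\big)=\E\big(c(0)P_0^c(X_0,\dots,X_{k-1}\text{ bad};\ X_k\text{ good})\big).
\]
Summing over $k$ gives $\bar c\,E_Q(T_1)=\E(c(0))$, where both sides may be infinite. By the ergodic theorem, $T_k/k$ converges a.s.\ to $E_Q(T_1)$. Thus $N_n:=\max\{k:T_k\leq n\}$ satisfies
\[
\frac{N_n}n\longrightarrow\frac{\bar c}{\E(c(0))}\in[0,1]\qquad\text{almost surely.}
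\]
Moreover $\max_{l\leq n}|X_l-\hat X_{N_l}|=o(\sqrt n)$ almost surely, because the right-hand side of \eqref{eq:excursion} is stationary and square integrable. Therefore the conditional law of $(X_{\lfloor nt\rfloor}/\sqrt n)_{t\geq0}$ converges in $Q$-probability to the law of $\sigma\mathbf B$, where
\[
\sigma^2:=\frac{\hat\sigma^2\,\bar c}{\E(c(0))}.
\]

\medskip\noindent\emph{Step 4: conclusion.} Under the law of Lemma \ref{lem:law}, the walk reaches a good vertex after finitely many steps. The environment seen from that vertex has a law that is absolutely continuous with respect to $Q$. Convergence in probability is preserved by such a change of measure, and the initial steps do not affect the scaling limit. So the reinforced walk converges to $\sigma\mathbf B$. By Step 2, $\sigma>0$ if and only if $\E(c(0))<\infty$, and Lemma \ref{lem:mean} completes the proof.
\end{proof}

\end{document}
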